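\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\be}{\mathbf{e}}

\begin{document}

\title{Balanced legs and symplectic rational balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{57R17, 57K33, 57K43}

\begin{abstract}
We classify the contact structures that bound symplectic rational homology balls on all Seifert fibered spaces over $S^2$ with positive Euler number, and on all Seifert fibered $L$-spaces over $S^2$. For positive Euler number they are exactly the structures obtained from $S^3$ or a universally tight $L(m^2,mh-1)$ by adding balanced pairs of complementary legs, and when there are three singular fibers we count them. On a negative definite $L$-space only the Milnor fillable structure can occur. This proves two conjectures of Etnyre, Ozbagci and Tosun. It also shows that no oppositely oriented Brieskorn sphere, with any number of singular fibers, bounds a symplectic rational homology ball, which settles Gompf's conjecture for that orientation.
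\end{abstract}

\maketitle

\section{Introduction}

Many Seifert fibered spaces bound smooth rational homology balls, but few of them bound symplectic ones. For lens spaces the symplectic problem is solved \cite{Lisca08, CL, EOT1}: the contact manifolds that occur are the universally tight $L(m^2,mh-1)$, where $0<h\leq m$ are coprime. We call these \emph{Wahl lens spaces}, and read the case $m=h=1$ as the tight $S^3$. Bhupal and Stipsicz \cite{BS} treated Milnor fillable structures on Seifert fibered spaces. Etnyre, Ozbagci and Tosun \cite{EOT1, EOT2} studied arbitrary contact structures when there are three singular fibers, and Alfieri, Cavallo and Matkovi\v c \cite{ACM} found obstructions for Brieskorn spheres.

Let $Y=Y(e_0;r_1,\ldots,r_k)$ be the result of $e_0$-surgery on an unknot and $(-1/r_i)$-surgery on $k$ of its meridians, where $e_0\in\Z$ and $r_i\in(0,1)\cap\Q$. Its \emph{Euler number} is
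\[
e(Y)=e_0+r_1+\cdots+r_k .
\]
The manifold is a rational homology sphere when $e(Y)\neq0$, and its star-shaped plumbing graph is negative definite when $e(Y)<0$. We call $Y$ \emph{small} if $k=3$, and call two legs \emph{complementary} if $r_i+r_j=1$. A weak filling of a rational homology sphere can be deformed to a strong one \cite{OO}, so we simply speak of symplectic fillings.

Lecuona \cite{Lecuona} determined which small Seifert fibered spaces with complementary legs bound smooth rational homology balls. The symplectic counterpart of her theorem involves the condition
\begin{equation}\label{eq:euler}
e(Y)=\frac{m^2}{nm^2-mh+1}\qquad\text{for some $n\geq1$ and coprime $0<h\leq m$.}
\end{equation}

\begin{theorem}[Etnyre--Ozbagci--Tosun 2025, {\cite[Theorems 1.2, 1.7, 1.11]{EOT2}}]\label{thm:eot}
Let $Y$ be a small Seifert fibered space with $r_1+r_3=1$.
\begin{enumerate}
\item If $e_0\leq-2$, then $Y$ bounds no symplectic rational homology ball.
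\item If $e_0=-1$ and the legs are uniquely complementary, then $Y$ bounds one if and only if \eqref{eq:euler} holds.
\item If $e_0\geq0$, then some balanced contact structure on $Y$ bounds one if and only if \eqref{eq:euler} holds.
\end{enumerate}
\end{theorem}

Here \emph{uniquely complementary} means that no initial part of the second leg is complementary to an initial part of another leg. The term \emph{balanced} is recalled below. In this paper we remove both restrictions, allow any number of singular fibers, and show that for $e(Y)>0$ complementary legs are forced by the existence of the filling.

\subsection{Symplectic rational homology balls}
Let $(M_e,\xi_e)$ be the contact manifold supported by the open book whose page is an annulus and whose monodromy is the $e$th power of the right-handed Dehn twist. It is the circle bundle over $S^2$ with Euler number $e$, and the cores of the pages are Legendrian fibers with zero twisting relative to the fibration. A \emph{fiber presentation} of a contact structure on $Y(e_0;r_1,\ldots,r_k)$ describes it by contact $(-1/r_i)$-surgeries on $k$ of these fibers in $(M_{e_0},\xi_{e_0})$. These are the diagrams of \cite{GLS, LS, CM3}.

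We call each of the $k$ surgeries a \emph{leg}. Write $1/r=[a_1,\ldots,a_\ell]=a_1-1/[a_2,\ldots,a_\ell]$ with all $a_j\geq2$. By \cite{DGS}, a leg is Legendrian surgery on knots $K_1,\ldots,K_\ell$, where $K_1$ is the fiber stabilized $a_1-1$ times and $K_j$ is a push-off of $K_{j-1}$ stabilized $a_j-2$ more times. All knots are oriented by the fibration. A leg is \emph{consistent} if all its stabilizations have one sign. Two legs form a \emph{balanced pair} if they are complementary, consistent, and of opposite signs. To \emph{cancel} a balanced pair is to delete both legs and increase $e_0$ by one. This does not change the Euler number.

\begin{theorem}\label{thm:main}
Let $Y=Y(e_0;r_1,\ldots,r_k)$ with $k\geq3$ and $e(Y)>0$. A contact structure $\xi$ on $Y$ bounds a symplectic rational homology ball if and only if it has a fiber presentation that reduces, by cancelling balanced pairs, to a presentation of a Wahl lens space with at most two legs. In that case every fiber presentation of $\xi$ reduces in this way, and $\xi$ bounds a Stein rational homology ball.
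\end{theorem}

\begin{corollary}\label{cor:manifolds}
Such a $Y$ bounds a symplectic rational homology ball if and only if it can be written as
\[
Y(e_0;\,t_1,1-t_1,\ldots,t_j,1-t_j,\,s_1,\ldots,s_i)
\]
where $i\leq2$ and $Y(e_0+j;s_1,\ldots,s_i)$ is, as an oriented manifold, $S^3$ or some $L(m^2,mh-1)$ with $0<h<m$ coprime.
\end{corollary}

\begin{remark}
The new content of Theorem~\ref{thm:main} is the obstruction. The fillings come from the round handle construction of \cite{EOT1, EOT2}. Examples with more singular fibers were announced in \cite[Remark~1.18]{EOT2}, and Cavallo and Matkovi\v c \cite{CM3} have built Stein fillings, including rational homology balls, from any number of balanced pairs.
\end{remark}

For small Seifert fibered spaces we can also count the contact structures.

\begin{theorem}\label{thm:small}
A small Seifert fibered space $Y$ with $e(Y)>0$ bounds a symplectic rational homology ball if and only if it has complementary legs and satisfies \eqref{eq:euler}.

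In that case order the legs so that $r_1=b/a=1-r_3$ in lowest terms, let $0<b^*<a$ be the inverse of $b$ modulo $a$, and set
\[
N=\min\{n,b^*\}+\min\{n,a-b^*\}.
\]
The number of isotopy classes of contact structures on $Y$ that bound symplectic rational homology balls is
\[
\begin{array}{c|cc}
 & m=1 & m>1\\ \hline
r_2\notin\{r_1,r_3\} & N & 2N\\
r_2\in\{r_1,r_3\} & 2N-1 & 4N-2
\end{array}
\]
\end{theorem}

\begin{remark}
Thus the characterization in Theorem~\ref{thm:eot}(2) holds without the word ``uniquely'', as expected in \cite[Remark~1.8]{EOT2}. Theorem~\ref{thm:main} also proves the conjecture in \cite[Remark~1.12]{EOT2} that for $e_0\geq0$ only balanced structures bound. When $Y$ has more than one complementary pair, as $Y(0;\frac13,\frac13,\frac23)$ does, ``balanced'' has to mean that some pair is balanced.
\end{remark}

\begin{remark}
Our numbers disagree with three statements in \cite{EOT2}. The exact counts $n$ and $2n$ in Theorem~1.7 there do not take into account the two choices of sign on the balanced pair, which can give different spin$^c$ structures. In the setting of Remark~1.9 there we find $a$ structures rather than at least $a^2$. In Theorem~1.15(2)(a) there we find four rather than six; see Example~\ref{ex}. We recover the other counts in that theorem.
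\end{remark}

When $e(Y)<0$, the manifold $Y$ is the link of a surface singularity and carries a Milnor fillable contact structure $\xi_{can}$.

\begin{theorem}\label{thm:negative}
Let $Y=Y(e_0;r_1,\ldots,r_k)$ with $k\geq3$ and $e(Y)<0$. Suppose that $Y$ is an $L$-space or that $e_0\leq-3$. Then $(Y,\xi)$ bounds a symplectic rational homology ball if and only if $\xi$ is contactomorphic to $\pm\xi_{can}$ and the plumbing graph of $Y$ is one of those listed by Bhupal and Stipsicz in \cite[Figures 1 and 2]{BS}.
\end{theorem}

For $k=3$ and $e_0\leq-3$ this is proved in \cite{EOT1}, and the same method handles larger $k$. The main case is that of $L$-spaces with $e_0=-2$, which was conjectured in \cite[Section~1.1]{EOT1} and verified in \cite{EOT2} for complementary legs. Theorems~\ref{thm:main} and~\ref{thm:negative}, with the case of lens spaces, cover every Seifert fibered $L$-space over $S^2$.

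The obstructions in \cite{EOT2} come from computing Gompf's invariant $\theta$ \cite{Gompf98}, which is $-2$ on the boundary of a symplectic rational homology ball; see also \cite{BO}. We argue differently. In Section~\ref{sec:zero} we show that every fillable structure with a zero twisting fiber has a fiber presentation, and hence a planar open book. In Section~\ref{sec:positive} we analyze positive factorizations of its monodromy, using the multiplicities of Plamenevskaya and Van Horn-Morris \cite{PV}. Matkovi\v c \cite{M2} used these to decide fillability when $k=3$ and $e_0=-1$. Our main observation is that every positive factorization matches some of the legs in pairs, and that each deviation from a balanced pair costs a Dehn twist. Section~\ref{sec:negative} reduces Theorem~\ref{thm:negative} to a statement about lattices, which is proved in Section~\ref{sec:roots}. Theorem~\ref{thm:small} is proved in Section~\ref{sec:count}. We use convex surface theory and the Farey graph as in \cite{H1} and \cite[Section~2]{EOT1}.

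\subsection{Brieskorn spheres and spherical $3$-manifolds}
Gompf \cite{Gompf13} conjectured that no nontrivial Brieskorn sphere, with either orientation, bounds a pseudoconvex domain in $\mathbb{C}^2$. Such a domain would be a Stein homology ball. Orient $\Sigma(p_1,\ldots,p_k)$ as a singularity link. Symplectic rational homology ball fillings of $-\Sigma(p_1,\ldots,p_k)$ were excluded in \cite{ACM} for $k=3$, and for $k>3$ in the absence of half convex Giroux torsion. It was then shown in \cite{CM3} that such torsion can occur in Stein fillable Seifert fibered spaces, and the general case was left open. Complementary legs have equal multiplicities, while the $p_i$ are pairwise coprime. So Corollary~\ref{cor:manifolds} gives the following.

\begin{corollary}
No oppositely oriented Brieskorn homology sphere $-\Sigma(p_1,\ldots,p_k)$ with $k\geq3$ singular fibers bounds a symplectic rational homology ball. In particular, none bounds a pseudoconvex domain in $\mathbb{C}^2$.
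\end{corollary}

Theorem~\ref{thm:small} also lowers the bound of six in \cite[Corollary~1.16]{EOT2} to its sharp value.

\begin{corollary}\label{cor:spherical}
On an oriented spherical $3$-manifold, at most four isotopy classes of contact structures bound symplectic rational homology balls. This bound is attained.
\end{corollary}

\subsection{Final remarks and questions}
Suppose that a small Seifert fibered space $Y$ with $e(Y)>0$ bounds a symplectic rational homology ball. Then $Y$ has complementary legs and $e_0\geq-1$, so Theorem~\ref{thm:eot}(1) applies to $-Y$. This answers \cite[Question~1.19]{EOT2} for these manifolds.

\begin{corollary}
No small Seifert fibered space bounds symplectic rational homology balls with both of its orientations.
\end{corollary}

We quote two results from recent preprints of Cavallo and Matkovi\v c, stated below as Theorems~\ref{thm:cmpos} and~\ref{thm:cmneg}. For small $L$-spaces, which include all the manifolds in Theorem~\ref{thm:eot}, they can be replaced by \cite{Wu, GLS, LS, Ghiggini}.

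Among Seifert fibered spaces over $S^2$, we leave open the negative definite ones that have $e_0\in\{-1,-2\}$ and are not $L$-spaces. This is what remains of \cite[Conjecture~1.17]{EOT2}, and it includes the rest of Gompf's conjecture. We also do not classify the fillings themselves.

\begin{question}
Is every symplectic rational homology ball in Theorem~\ref{thm:main} obtained from a filling of a Wahl lens space by attaching the cobordisms of Lemma~\ref{lem:cancel}?
\end{question}

\section{Seifert fibered spaces with zero twisting fibers}\label{sec:zero}

\subsection{Invariant contact structures}
Let $\alpha$ be a contact form that is invariant under the circle action of a Seifert fibration, and let $X$ generate the action. The function $\alpha(X)$ descends to the base. Let $\Gamma$ be its zero set, which we assume misses the cone points, and let $R_\pm$ be the regions where it is positive and negative. Then $\Gamma$ is a multicurve, and the fibers over it are Legendrian with zero twisting. The torus over a circle that crosses $\Gamma$ transversely in two points is convex, with two vertical dividing curves. The structure $\xi_e$ is invariant, with $\Gamma$ a single circle whose fibers are the cores of the pages.

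Lutz \cite{Lutz} showed that $R_\pm$ determine an invariant contact structure up to equivariant isotopy. The proof allows cone points. After rescaling, two such forms differ by a basic form $\beta$. Since $\beta\wedge d\beta=0$, the segment joining them consists of contact forms, and Gray's theorem applies. The resulting isotopy slides the Legendrian fibers along $\Gamma$.

\begin{lemma}\label{lem:consistent}
Surgery along a consistent leg, on a fiber over $\Gamma$, produces an invariant contact structure with the same $\Gamma$ and one new cone point. The cone point lies in $R_+$ for one sign of the leg and in $R_-$ for the other.
\end{lemma}

\begin{proof}
Take the $T^2$-invariant solid torus in which the characteristic slopes turn from the meridian $-1/r$ to just past the fiber slope. Its quotient by the fiber direction is a disk with one cone point, and $\Gamma$ is a concentric circle. Choose a subdisk that contains the cone point and meets $\Gamma$ in one arc. Its preimage is a universally tight solid torus with two vertical dividing curves, so by \cite{H1} it is the surgery torus of a consistent leg. Reversing the coorientation changes the sign of the leg and exchanges $R_+$ and $R_-$. We perform the surgery by gluing in this model equivariantly.
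\end{proof}

\begin{lemma}\label{lem:toric}
Suppose a fiber presentation of $(Y,\xi)$ has at most two legs, which are consistent and, if there are two, of opposite signs. If $e(Y)>0$, then $(Y,\xi)$ is a universally tight lens space or $S^3$. If $e(Y)=0$, it is the tight $S^1\times S^2$. In both cases it is Stein fillable.
\end{lemma}

\begin{proof}
Set $r_i=0$ for a missing leg. By Lemma~\ref{lem:consistent} and Lutz's theorem, $\xi$ is the $T^2$-invariant structure whose characteristic slopes turn from one meridian to the other and pass the fiber slope exactly once. Let $f$ be the fiber and $\mu$ the meridian of the first surgery curve, and label the slope of $\mu-xf$ by $x$. Then $x$ increases from $r_1$ to $+\infty$, and then from $-\infty$ to $-e_0-r_2$. The total rotation is less than $\pi$ if $e(Y)>0$ and equals $\pi$ if $e(Y)=0$. These are the standard models of the structures in the statement.
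\end{proof}

The next lemma is the construction of \cite[Proposition~3.2]{EOT2} in our setting.

\begin{lemma}\label{lem:cancel}
If $(Y',\xi')$ is obtained from a fiber presentation of $(Y,\xi)$ by cancelling a balanced pair, then there is a Stein rational homology cobordism from $(Y',\xi')$ to $(Y,\xi)$.
\end{lemma}

\begin{proof}
First perform only the surgeries on the balanced pair. This gives an invariant structure on $Y(e_0;r,1-r)$ in which $\Gamma$ is a circle with one cone point on each side. The same description fits the fiber sum, along Legendrian fibers, of $(M_{e_0+1},\xi_{e_0+1})$ and the tight $Y(-1;r,1-r)=S^1\times S^2$. So the two agree by Lutz's theorem. Slide the fibers of the other legs along $\Gamma$ into the first summand. We conclude that $(Y,\xi)$ is obtained from $(Y',\xi')\sqcup S^1\times S^2$ by removing standard neighborhoods of two Legendrian fibers and gluing the boundaries, matching meridians and dividing curves.

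This is the effect of a Weinstein round $1$-handle \cite{Avdek}. Filling $S^1\times S^2$ with $S^1\times D^3$ gives a Stein cobordism from $Y'$ to $Y$ with one $1$-handle and one $2$-handle. The fiber has infinite order in $H_1(S^1\times S^2)$, so the two handles cancel in rational homology.
\end{proof}

\subsection{Fillable contact structures}
For $k>3$, a tight structure with a zero twisting fiber need not have a fiber presentation; see \cite{CM3}. We show that a fillable one does. We need a case of the principle that admissible transverse surgery preserves weak fillability (compare \cite{Gay, BE, Wendl13}), and we include a proof.

\begin{lemma}\label{lem:cut}
Let $(Y,\xi)$ be strongly fillable. Let $V\subset Y$ be a solid torus on which $\xi=\ker(\cos t\,d\phi_1+\sin t\,d\phi_2)$, where $0\leq t\leq t_2<\pi$ and the $\phi_2$-circles are collapsed at $t=0$. Suppose the characteristic leaves of $\{t=t_1\}$ are longitudes of $V$, where $0<t_1<t_2$. Then removing $\{t<t_1\}$ and collapsing these leaves gives a weakly fillable contact manifold.
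\end{lemma}

\begin{proof}
Attach a cylindrical end to a strong filling. The part of the end over $V$ is toric, and outside a compact set its moment image is the wedge $0\leq\arg\leq t_2$. From a distant point of the ray $\arg=0$ draw the ray $\lambda$ in direction $t_1$. Make a symplectic cut along $\lambda$, discarding the sector between $\lambda$ and the ray $\arg=0$. The new corner is smooth because the collapsed leaves are longitudes.

Now truncate the end along a still more distant hypersurface. Over the wedge, take it to be the preimage of a straight line that crosses every ray of the wedge, and elsewhere take it transverse to the Liouville field. This hypersurface is the surgered manifold. Over the line, the symplectic form restricts to $ds\wedge(c_1d\phi_1+c_2d\phi_2)$, where $s$ parametrizes the line and $(c_1,c_2)$ is its direction. The surgered contact structure is $\ker(\cos\tau(s)\,d\phi_1+\sin\tau(s)\,d\phi_2)$, where $\tau$ increases from $t_1$ and agrees with $\arg$ near $t_2$. The quantity $c_2\cos\tau-c_1\sin\tau$ does not vanish for $\tau\in[0,t_2]$, so the symplectic form is positive on the contact planes.
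\end{proof}

\begin{proposition}\label{prop:normal}
Let $Y=Y(e_0;r_1,\ldots,r_k)$ be a rational homology sphere with $k\geq3$. Every fillable contact structure on $Y$ with a zero twisting Legendrian regular fiber has a fiber presentation.
\end{proposition}

\begin{proof}
We begin as in \cite{GLS, LS}. Vertical annuli from the zero twisting fiber supply bypasses that thicken standard neighborhoods of the singular fibers to disjoint solid tori $V_i$, each with two vertical dividing curves. The complement is a product $P\times S^1$ with vertical dividing curves on its boundary, and a tight structure on such a product is isotopic to an invariant one \cite[Section~4.3]{H2}. Replace each $V_i$ by a standard neighborhood of a Legendrian fiber, with meridian chosen so that $V_i$ has surgery coefficient $-1/r_i$. We see that $\xi$ is obtained by contact $(-1/r_i)$-surgeries on Legendrian fibers of an invariant structure on $M_{e_0}$. By Lutz's theorem, it remains to show that its multicurve $\Gamma$ is connected.

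Legendrian surgery on a further fiber over $\Gamma$ preserves fillability and $\Gamma$, and raises $e_0$ by one. So we may assume $e_0\geq0$. The structure on $V_i$ is given by a decorated minimal path
\[
s_0=-1/r_i<s_1<\cdots<s_{p-1}=-1<s_p=0
\]
in the Farey graph. If $p\geq2$, the solid torus corresponding to $s_0,s_1,s_2$ has only one basic slice, so it is a $T^2$-invariant solid torus with its boundary perturbed to be convex. Apply Lemma~\ref{lem:cut} at the slope $s_1$. This deletes $s_0$ from the path and increases $r_i$. The new manifold is weakly fillable and has positive Euler number, so it is strongly fillable, and we can repeat.

Eventually each path is a single edge, and each $V_i$ is a standard neighborhood of a Legendrian regular fiber. We have then reached a fillable invariant structure on a circle bundle over $S^2$, with the same $\Gamma$. If an invariant structure on a circle bundle is tight and some component of the complement of $\Gamma$ is a disk, then $\Gamma$ is connected \cite[Proposition~4.1]{Giroux}. On $S^2$ there is always such a disk.
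\end{proof}

\section{Symplectic rational homology ball fillings when $e(Y)>0$}\label{sec:positive}

Structures without a zero twisting fiber are handled by the following result.

\begin{theorem}[Cavallo--Matkovi\v c 2026, {\cite[Proposition~1.7]{CM2}}]\label{thm:cmpos}
Let $Y=Y(e_0;r_1,\ldots,r_k)$ with $k\geq3$ and $e(Y)>0$. If $\xi$ is tight and has no zero twisting fiber, then the contact invariant $c^+(\xi)$ has nonzero image in $HF_{\mathrm{red}}(-Y)$.
\end{theorem}

As observed in \cite{ACM}, such a $\xi$ bounds no symplectic rational homology ball. If it did, $c^+(\xi)$ would have degree $0=d(-Y,\mathfrak s_\xi)$ and so would be even. But $-Y$ bounds a negative definite star-shaped plumbing, so $HF^+(Y)$ is even \cite[Corollary~1.4]{OS}, and by duality the reduced part of $HF^+(-Y)$ is odd.

Theorem~\ref{thm:main} now follows from the next proposition.

\begin{proposition}\label{prop:reduce}
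Suppose that a contact manifold given by a fiber presentation bounds a symplectic rational homology ball. Then cancelling suitable balanced pairs leaves a presentation, with at most two legs, of a Stein fillable contact structure.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:manifolds}]
Wahl lens spaces bound Stein rational homology balls \cite{Lisca08}, so the condition is sufficient by Lemma~\ref{lem:cancel}.

Conversely, suppose $(Y,\xi)$ bounds a symplectic rational homology ball. Then $\xi$ has a zero twisting fiber, and so it has a fiber presentation by Proposition~\ref{prop:normal}. Proposition~\ref{prop:reduce} reduces any such presentation to a tight $(Y_0,\xi_0)$, where $Y_0$ is a lens space or $S^3$. The cobordisms of Lemma~\ref{lem:cancel} show that $Y_0$ bounds a smooth rational homology ball and that $\theta(\xi_0)=\theta(\xi)=-2$. A tight lens space with these two properties is a Wahl lens space. This is deduced from Lisca's classification \cite{Lisca07} in \cite[Section~9]{EOT1}, and is recalled in the proof of \cite[Theorem~3.3]{EOT2}.

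For the corollary, we need only add that the signs on the legs $s_1,\ldots,s_i$ can be chosen to give a universally tight structure, by Lemma~\ref{lem:toric}.
\end{proof}

\subsection{Positive factorizations}
We recall the planar open book of a fiber presentation \cite{LS, M2, CM3}. The page is an annulus, with boundary components $\partial_+$ and $\partial_-$, in which one \emph{hole} is made for each stabilization. The core $\gamma_0$ separates $\partial_+$ and the positive holes from $\partial_-$ and the negative holes. A hole $\alpha$ belongs to a leg and has a sign $\epsilon_\alpha=\pm1$. It has \emph{level} $j$ if its stabilization is first made on $K_j$, and then its \emph{height} $t_\alpha=\ell-j+1$ is the number of knots that carry this stabilization. The knot $K_j$ is the curve obtained by sliding $\gamma_0$ over the holes of its leg with level at most $j$. The monodromy is a product of $e_0$ twists about $\gamma_0$, one right-handed twist about each knot of each leg, and one right-handed twist about each hole.

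Since $a_1\geq2$, every leg has a hole of height $\ell$. Conversely, any nonempty finite family of positive heights, with signs, is the family of holes of exactly one leg.

For a curve $\gamma$ and a boundary component $\beta$ of the page, let $\gamma(\beta)$ be $1$ if $\gamma$ separates $\beta$ from $\partial_+$ and $0$ otherwise. The sum of $\gamma(\beta)\gamma(\beta')$ over the twists in a factorization, counted with sign, depends only on the monodromy \cite{PV}. A factorization into $T$ right-handed twists therefore gives vectors $v_\beta=(\gamma(\beta))_\gamma\in\{0,1\}^T$ whose inner products can be read from the original factorization. Put $\sigma=v_{\partial_-}$. For a hole $\alpha$, put $w_\alpha=v_\alpha$ if $\alpha$ is positive and $w_\alpha=\sigma-v_\alpha$ if it is negative. We find
\begin{equation}\label{eq:sigma}
\sigma\cdot\sigma=e_0+\sum_i\ell_i,\qquad \sigma\cdot w_\alpha=t_\alpha,
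\end{equation}
and
\begin{equation}\label{eq:gram}
w_\alpha\cdot w_\beta=
\begin{cases}
\min\{t_\alpha,t_\beta\}+\delta_{\alpha\beta}&\text{if $\alpha,\beta$ are in the same leg,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Let $S$ be the support of $\sigma$. The entries of $w_\alpha$ lie in $\{0,1\}$ on $S$ and in $\{0,\epsilon_\alpha\}$ off $S$. As $w_\alpha\cdot w_\alpha=\sigma\cdot w_\alpha+1$, we have
\begin{equation}\label{eq:shape}
w_\alpha=\mathbf 1_{A_\alpha}+\epsilon_\alpha\be_{c(\alpha)},\qquad |A_\alpha|=t_\alpha,
\end{equation}
for a subset $A_\alpha\subset S$ and an index $c(\alpha)\notin S$. We call $c(\alpha)$ the \emph{color} of $\alpha$.

\begin{definition}
A \emph{system} for a collection of legs assigns to each hole a finite set $A_\alpha$ and a color $c(\alpha)\notin U=\bigcup_\beta A_\beta$, so that \eqref{eq:gram} and \eqref{eq:shape} hold. Its \emph{defect} is
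\[
\delta=|U|+\#\{\text{colors}\}-\#\{\text{holes}\}.
\]
\end{definition}

\begin{lemma}\label{lem:defect}
Every system has $\delta\geq0$ and $|U|\geq\sum_i(\ell_i-r_i)$. If $\delta=0$, then $|U|=\sum_i(\ell_i-r_i)$, and in particular $\sum_ir_i$ is an integer.
\end{lemma}

\begin{proof}
First consider one leg. Take orthonormal vectors $\be_1,\ldots,\be_\ell$ and $\mathbf f_\alpha$, one for each hole. Set $\widehat\sigma=\be_1+\cdots+\be_\ell$, and set $\widehat w_\alpha=\be_j+\cdots+\be_\ell+\mathbf f_\alpha$ for $\alpha$ of level $j$. The $\widehat w_\alpha$ are linearly independent. Their orthogonal complement has the basis
\[
y_j=\be_j-\be_{j-1}-\sum_{\alpha\text{ of level }j}\mathbf f_\alpha\qquad(1\leq j\leq\ell,\ \be_0=0).
\]
The Gram matrix of the $y_j$ is tridiagonal, with $a_1,\ldots,a_\ell$ on the diagonal and $-1$ next to it, and $\widehat\sigma\cdot y_j=\delta_{1j}$. So the projection of $\widehat\sigma$ to this complement has squared length $1/[a_1,\ldots,a_\ell]=r$. Its projection to the span of the $\widehat w_\alpha$ thus has squared length $\ell-r$.

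In a system, the $w_\alpha$ of one leg have the same Gram matrix as the $\widehat w_\alpha$, and $\mathbf 1_U\cdot w_\alpha=\widehat\sigma\cdot\widehat w_\alpha$. Different legs are orthogonal. Hence the $w_\alpha$ are independent, and the projection of $\mathbf 1_U$ to their span has squared length $\sum(\ell_i-r_i)$. This span has codimension $\delta$ in the coordinate space of $U$ and the colors, and the lemma follows.
\end{proof}

Call a color \emph{shared} if it occurs in more than one leg. Call a hole \emph{upper} if its color is shared, and \emph{lower} otherwise. Let $U_i$ be the union of the sets $A_\alpha$ over the lower holes of the $i$th leg.

\begin{lemma}\label{lem:blocks}
In any system the following hold.
\begin{enumerate}
\item Each shared color occurs in exactly two legs, and each leg has at most one shared color. So the shared colors match some of the legs in pairs.
\item The upper holes of a matched leg are the holes of its truncation to the first $\ell_i-|U_i|$ knots. The two truncations in a matched pair are consistent and have opposite signs, and the sets $A_\alpha\setminus U_i$ form a system for them.
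\item The lower holes of a leg, if there are any, form a system for a single leg.
\item Call the systems in (2) and (3) the upper and lower \emph{blocks}. Distinct blocks have no elements or colors in common, and $\delta$ is the sum of their defects.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\alpha\neq\beta$, the product $w_\alpha\cdot w_\beta$ is $|A_\alpha\cap A_\beta|$ if the colors differ and $|A_\alpha\cap A_\beta|+\epsilon_\alpha\epsilon_\beta$ if they agree. So \eqref{eq:gram} gives four rules.
\begin{enumerate}
\item[(a)] In different legs, holes of different colors have disjoint sets.
\item[(b)] In different legs, holes of the same color have opposite signs, and their sets meet in one element.
\item[(c)] In one leg, holes of different colors with $t_\alpha\leq t_\beta$ have $A_\alpha\subset A_\beta$.
\item[(d)] In one leg, holes of the same color have the same sign, because $|A_\alpha\cap A_\beta|\leq\min\{t_\alpha,t_\beta\}$.
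\end{enumerate}
By (b), no color occurs in three legs. Let $\alpha$ be an upper hole of the $i$th leg, and let $\alpha'$ be a hole of the same color in another leg. Let $\beta$ be a hole of the $i$th leg with a different color. Then $A_\alpha$ meets $A_{\alpha'}$ and $A_\beta$ does not. So (c) forces $t_\beta<t_\alpha$ and $A_\beta\subset A_\alpha$. If $\beta$ were also upper, we would get $t_\alpha<t_\beta$ in the same way. This proves (1).

It also follows that $U_i\subset A_\alpha$, and the inclusion is proper because $U_i$ misses $A_{\alpha'}$. So upper holes have height greater than $|U_i|$, while lower holes have height at most $|U_i|$. Thus the upper holes are those of level at most $\ell_i-|U_i|$, and their heights in the truncated leg are $t_\alpha-|U_i|$. Deleting $U_i$ lowers all products among them by $|U_i|$. By (a), it does not change their products with other legs. The claim about signs follows from (b) and (d). This proves (2).

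Item (3) holds because the heights and signs of the lower holes define a leg. Item (4) follows from (a) and the construction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
A rational homology ball is minimal. By Wendl's theorem \cite{Wendl10}, it is therefore the total space of a Lefschetz fibration given by a positive factorization of our monodromy. If there are $H$ holes and $T$ twists, its Euler characteristic is $T-H$, so $T=H+1$. The elements of $U$ and the colors are distinct twists, so the associated system has $\delta\leq1$.

By Lemmas~\ref{lem:defect} and~\ref{lem:blocks}, at most one block has positive defect. Call the legs involved in that block, together with their partners, \emph{exceptional}. There are at most two of them. A lower block always has positive defect, since a single $r\in(0,1)$ is not an integer. So the other legs have no lower holes, and they are matched in pairs whose blocks have defect zero. The two lemmas show that each such pair is balanced. If its legs have lengths $\ell$ and $\ell'$, it uses exactly $\ell+\ell'-1$ elements of $S$, and no other leg uses these elements.

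Cancel all these pairs. Let $e_0'$ be the new value of $e_0$, and let $U'$ be the union of the sets $A_\alpha$ of the exceptional legs. By \eqref{eq:sigma},
\begin{equation}\label{eq:rest}
|U'|\leq e_0'+\sum_{i\text{ exceptional}}\ell_i .
\end{equation}
Suppose the exceptional legs, if any, are unmatched. Then they use disjoint subsets of $U'$ of sizes at least $\ell_i$, so $e_0'\geq0$. The remaining presentation is Legendrian surgery on the Stein fillable $(M_{e_0'},\xi_{e_0'})$.

Suppose instead that they form a matched pair, say the first two legs. Let their truncations have lengths $\ell_i'=\ell_i-|U_i|$ and invariants $r_i'$. Applying Lemma~\ref{lem:defect} to the upper block and then using \eqref{eq:rest}, we get
\[
\ell_1'+\ell_2'-r_1'-r_2'\leq|U'|-|U_1|-|U_2|\leq e_0'+\ell_1'+\ell_2' .
\]
So $e_0'+r_1'+r_2'\geq0$, and the truncated presentation is Stein fillable by Lemma~\ref{lem:toric}. The remaining presentation is obtained from it by Legendrian surgery.
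\end{proof}

\section{Symplectic rational homology ball fillings when $e(Y)<0$}\label{sec:negative}

Let $G$ be the plumbing graph of $Y$, with $d$ vertices of weights $-a_v$. Let $\Lambda$ be the lattice generated by the vertices, with the negative of the intersection form. Thus $v\cdot v=a_v$, and $v\cdot v'=-1$ for adjacent vertices. For $x\in\Lambda$, let $m_v(x)$ be the coefficient of $v$. We order $\Lambda$ by comparing these coefficients, and set
\[
\chi_0(x)=\frac12\Big(x\cdot x-\sum_vm_v(x)(a_v-2)\Big).
\]
The graph is \emph{rational} if $\chi_0(x)\geq1$ for all $x>0$ \cite{Artin}. This holds exactly when $Y$ is an $L$-space \cite{Nemethi}. If $x$ is the sum of all vertices plus one more copy of the central vertex, then $\chi_0(x)=2-e_0-k$. So an $L$-space has $e_0\leq1-k$, and in Theorem~\ref{thm:negative} either $e_0\leq-3$, or $e_0=-2$, $k=3$ and $G$ is rational.

\begin{theorem}[Cavallo--Matkovi\v c 2026, {\cite[Theorem~1.1]{CM1}}]\label{thm:cmneg}
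If $e(Y)<0$ and $e_0\leq-2$, then every fillable contact structure on $Y$ is Legendrian surgery on the plumbing diagram of $G$, with the unknot at $v$ stabilized $a_v-2$ times.
\end{theorem}

Orient the unknots so that adjacent ones have linking number one. The two diagrams in which all stabilizations have one sign give $\pm\xi_{can}$. Indeed, $\xi_{can}$ is filled by a Stein structure on the plumbing that satisfies the adjunction equality \cite{BdO}, and the Chern class of such a filling is determined by the contact structure \cite{LM}.

The next lemma is the mixed torus argument of \cite{CL, EOT1}.

\begin{lemma}\label{lem:mixed}
Suppose a structure in Theorem~\ref{thm:cmneg} bounds a symplectic rational homology ball $W$. Then, for each $i$, all stabilizations on the central vertex and on the $i$th leg have the same sign.
\end{lemma}

\begin{proof}
The central vertex and the $i$th leg together amount to one contact surgery, with smooth coefficient $e_0+r_i$, on an unknot with $\mathrm{tb}=-1$. The stabilizations are the signs on the minimal Farey path from $e_0+r_i$ to $-1$. If both signs occur, there are consecutive vertices $s_-<s_0<s_+$ whose two basic slices have opposite signs. The filling $W$ is exact. So by the theorem of Christian and Menke \cite{ChM}, it is obtained by attaching a round $1$-handle to a filling of $Y_1\sqcup Y_2$. Here $Y_1$ and $Y_2$ are the Dehn fillings of the two sides of the torus of slope $s_0$, along a Farey neighbor $s$ of $s_0$ that lies outside $[s_-,s_+]$.

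The path is minimal, so $s\notin[e_0+r_i,-1]$. No Farey edge crosses the edge from $-1$ to $\infty$, so $s=\infty$ or $s<e_0+r_i$. Hence the inner manifold $Y_1$ is a lens space. The outer manifold $Y_2$ is a connected sum of lens spaces or a Seifert fibered space with Euler number less than $e(Y)$. Both are rational homology spheres. The round handle cobordism therefore has $b_2=1$, and by Mayer--Vietoris its second rational homology injects into $H_2(W;\Q)=0$. This is a contradiction.
\end{proof}

When $e_0=-2$, the central vertex is not stabilized, and Lemma~\ref{lem:mixed} does not compare different legs. For this we use the following result, which is proved in the next section.

\begin{proposition}\label{prop:lattice}
Let $G$ be a rational star-shaped graph with three legs, central weight $-2$, and all $a_v\geq2$. Suppose $\Lambda$ is embedded in the standard lattice $\Z^d$, and let $\kappa=(1,\ldots,1)$. Assume that
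\begin{enumerate}
\item $\kappa\cdot v=\pm(a_v-2)$ for every vertex, with the sign constant on each leg, and
\item for each $i$, the set $\be_i+\{0,1\}^d$ contains an element of $\Lambda$.
\end{enumerate}
Then the sign in (1) can be taken to be constant on $G$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:negative}]
When $k=3$ or $e_0\leq-3$, the structure $\xi_{can}$ bounds a symplectic rational homology ball exactly for the listed graphs \cite[Theorems 1.4 and 1.6]{BS}. So it suffices to show that if a structure $\xi$ in Theorem~\ref{thm:cmneg} bounds such a ball $W$, then all its stabilizations have one sign. If $e_0\leq-3$, the central vertex is stabilized, and this follows from Lemma~\ref{lem:mixed}.

Now let $e_0=-2$, so that $k=3$ and $G$ is rational. Let $X$ be the Stein plumbing. Donaldson's theorem \cite{Donaldson}, applied to $X\cup-W$, embeds $\Lambda$ in $\Z^d$. The spin$^c$ structures of the two fillings glue, giving a characteristic vector $\kappa\in\Z^d$ such that $\kappa\cdot v$ is the rotation number at $v$. We have
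\[
-2=\theta(\xi)=-\kappa\cdot\kappa+3d-2(d+1),
\]
so $\kappa\cdot\kappa=d$, and we may take $\kappa=(1,\ldots,1)$. Condition (1) of Proposition~\ref{prop:lattice} is Lemma~\ref{lem:mixed}.

Condition (2) is a case of the obstruction of Greene and Jabuka \cite{GJ}; see also \cite{GO}. The vector $\kappa+2\be_i$ is the Chern class, modulo torsion, of a spin$^c$ structure on $X\cup-W$. Its restriction $\mathfrak t$ to $Y$ extends over $W$, so its correction term vanishes. By \cite[Corollary~1.5]{OS}, this correction term is the maximum of $\frac14(d-|\kappa+2\be_i-2x|^2)$ over $x\in\Lambda$. Hence $\kappa+2\be_i-2x\in\{\pm1\}^d$ for some $x\in\Lambda$, which is (2). Proposition~\ref{prop:lattice} completes the proof.
\end{proof}

\section{Roots in the plumbing lattice}\label{sec:roots}

This section proves Proposition~\ref{prop:lattice}. The light and heavy vectors below are the two shapes that appear in \cite{SSW}, and the proof of Lemma~\ref{lem:roots}(3) uses the computation sequences of Laufer \cite{Laufer}.

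Call a vertex \emph{positive}, \emph{negative} or \emph{neutral} according to the sign of $\kappa\cdot v$. The neutral vertices are those with $a_v=2$. We assume that both positive and negative vertices occur, and seek a contradiction. Replacing every $v$ by $-v$ exchanges the two signs, so each statement below has a mirror version.

Write $x_1,\ldots,x_d$ for the coordinates of $x$ in $\Z^d$, and say that $x$ \emph{contains} $v$ if $m_v(x)\neq0$. Set
\[
\chi(x)=\frac12(x\cdot x-\kappa\cdot x)=\frac12\sum_ix_i(x_i-1).
\]
Then $\chi(x+y)=\chi(x)+\chi(y)+x\cdot y$, and the same identity holds for $\chi_0$. For $x>0$ we have
\begin{align*}
\chi(x)&=\chi_0(x)+\sum_{v\text{ negative}}m_v(x)(a_v-2),\\
\chi(-x)&=\chi_0(x)+\sum_{v\text{ positive}}m_v(x)(a_v-2).
\end{align*}
If $x,y>0$ contain no common vertex, then $x\cdot y\leq0$, and so $\chi(x-y)\geq2$. Thus $\chi\geq1$ on $\Lambda\setminus\{0\}$. In other words, $\Lambda$ has no nonzero element in $\{0,1\}^d$.

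A \emph{root} is an element of $\Lambda$ with $\chi=1$. By the above, a root $x$ is either \emph{positive}, with $x>0$ containing no negative vertex, or \emph{negative}, with $x<0$ containing no positive vertex. In either case its vertices form a connected subgraph. The sum of the vertices of any connected subgraph without negative vertices is a positive root.

All but one of the coordinates of a root lie in $\{0,1\}$. If the remaining one is $x_i=-1$, we call $x$ \emph{light} with \emph{head} $i$. If it is $x_i=2$, we call $x$ \emph{heavy} with \emph{peak} $i$. Two light roots with the same head have positive product, and two heavy roots have nonnegative product. Condition (2) of the proposition says that every index is the peak of a heavy root.

\begin{lemma}\label{lem:roots}
Let $x$ and $x'$ be positive roots.
\begin{enumerate}
\item If $y$ is a negative root, then $x\cdot y\leq1$. If $x\cdot x'<0$, then $x+x'$ is a root.
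\item If $x$ and $x'$ contain a common vertex, then their coefficientwise minimum $x\wedge x'$ and maximum $x\vee x'$ are roots.
\item If $x<x'$, one can pass from $x$ to $x'$ through roots, adding at each step a vertex that has negative product with the current root. If $x$ is heavy, then all these roots are heavy.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $1\leq\chi_0(x-y)=2-x\cdot y$ and $1\leq\chi(x+x')=2+x\cdot x'$.

For (2), put $p=x\wedge x'\neq0$. Then $\chi(p)+\chi(x\vee x')=2+(x-p)\cdot(x'-p)\leq2$, so both terms equal $1$.

For (3), we have $x\cdot(x'-x)=-\chi(x'-x)<0$. So $x\cdot w<0$ for some vertex $w$ contained in $x'-x$, and $x+w$ is a root by (1). If $x$ is heavy, then $w$ must be light, with its head at an index where $x$ is positive. Then $x+w$ has no negative coordinate, so it is heavy. Now repeat.
\end{proof}

Let $I_+$ and $I_-$ be the sets of peaks of positive and of negative heavy roots. If a positive heavy root had a nonzero coordinate at the peak of a negative one, their product would be at least $2$, contradicting Lemma~\ref{lem:roots}(1). So $I_+$ and $I_-$ partition $\{1,\ldots,d\}$, and heavy roots of sign $\pm$ lie in $\Z^{I_\pm}$.

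Let $A$ be the largest connected subgraph of neutral vertices that contains the center. Let $G_\pm$ be the union of $A$ and the legs that have a vertex of sign $\pm$, so that $G_+\cap G_-=A$. A positive heavy root has $\kappa\cdot x>0$, so it contains a positive vertex, and hence all its vertices lie in $G_+$. By Lemma~\ref{lem:roots}(2) there is a largest positive root $Z_+$ with vertices in $G_+$, and it contains all of $G_+$. It is heavy if $I_+\neq\emptyset$. Let $D_+\subset G_+$ be the set of vertices contained in $Z_+-x$ for some positive heavy root $x$. Define $Z_-$ and $D_-$ by symmetry.

\begin{lemma}\label{lem:count}
We have $D_\pm\subset\Z^{I_\pm}$ and $|I_\pm|\leq|D_\pm|+1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:roots}(3), each vertex of $D_+$ is a difference of two positive heavy roots, so it lies in $\Z^{I_+}$. Let $x$ be a positive heavy root whose peak $i$ is not the peak of $Z_+$. Then $(Z_+-x)_i<0$, so $i$ is the head of a vertex in $D_+$. A vertex has at most one head, which gives the inequality.
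\end{proof}

Each neutral vertex has the form $\be_i-\be_{i'}$, and we view it as a directed edge between two indices. Orthogonal edges are disjoint, and edges with product $-1$ are consecutive. Since $A$ is a tree, it must be a chain $u_1,\ldots,u_q$ with
\[
u_s=\pm(\be_{i_s}-\be_{i_{s-1}}),
\]
where the sign is independent of $s$ and $E=\{i_0,\ldots,i_q\}$ has $q+1$ elements. Call a vertex outside $A$ but adjacent to it a \emph{gate}. There are gates of both signs. A gate has exactly one neighbor in $A$, so its coordinates on $E$ take exactly two values, which are consecutive integers. In particular, their sum is not zero.

\begin{proof}[Proof of Proposition~\ref{prop:lattice}]
We consider two cases.

\smallskip
\noindent{\bf Case (i):} Both $I_+$ and $I_-$ are nonempty. A negative gate is not in $D_+\subset G_+$. It has nonzero product with $Z_+\in\Z^{I_+}$, so it is not in $D_-$ either. The same holds for a positive gate. By Lemma~\ref{lem:count}, at most two vertices lie outside $D_+\cup D_-$. So there is exactly one gate of each sign, and all other vertices lie in $D_+\cup D_-$.

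Since $D_+$ is orthogonal to $D_-$ and $A$ is connected, we may assume that $A\subset D_+$. Then $E\subset I_+$. The vector $\mathbf 1_E$ is orthogonal to $A$ and to $D_-$, and hence to every vertex of $G_-$ except the negative gate. It is not orthogonal to that gate, so $\mathbf 1_E\cdot Z_-\neq0$. This contradicts $Z_-\in\Z^{I_-}$.

\smallskip
\noindent{\bf Case (ii):} One of the two sets is empty, say $I_-$. Then $d\leq|D_+|+1$. So $D_+=G_+$, and $G$ consists of $G_+$ and a single negative leaf $v$, adjacent to some $u\in A$. The negative root $-v$ is light, so
\[
v=\be_j-\sum_{l\in J}\be_l,\qquad |J|=a_v-1\geq2 .
\]
By Lemma~\ref{lem:roots}(1), every positive root $x$ has
\begin{equation}\label{eq:mu}
m_u(x)=-x\cdot v\leq1 .
\end{equation}
For each index $i$ choose a heavy root $z^i$ with peak $i$; it is positive. For $l\in J$, inequality \eqref{eq:mu} forces
\begin{equation}\label{eq:zl}
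m_u(z^l)=1,\qquad z^l_j=1,\qquad z^l_{l'}=0\quad\text{for } l'\in J\setminus\{l\}.
\end{equation}
It follows that
\begin{equation}\label{eq:nodiff}
\be_l-\be_{l'}\notin\Lambda\quad\text{for distinct } l,l'\in J,
\end{equation}
since $z^l-\be_l+\be_{l'}$ is a nonzero element of $\{0,1\}^d$.

Suppose first that $u$ is the center. Then $G_+$ is a chain. The sum of its vertices has nonnegative product with each of them, so it equals $Z_+$ by Lemma~\ref{lem:roots}(3). Thus heavy roots are sums over intervals. Any two of these intervals meet. Otherwise we could enlarge one until it is adjacent to the other, and obtain two heavy roots with product $-1$. Hence some vertex lies in all of the intervals. That vertex is not in $D_+$, a contradiction.

So $u$ is not the center, and is therefore an end of $A$. Number $A$ so that $u=u_1$ and the center is $u_c$, with $c\geq2$. The coordinates of $v$ at $i_1,\ldots,i_q$ are equal. They are not $1$ because $q\geq2$, and they are not $-1$ by \eqref{eq:nodiff}. So they are zero, and either $u_1=\be_{i_1}-\be_j$ or $u_1=\be_l-\be_{i_1}$ for some $l\in J$. In the second case, take $l'\in J\setminus\{l\}$. The root $z^{l'}$ contains $u_1$ but has $z^{l'}_l=0$, so some vertex $w\in G_+$ has head $l$. Then $w\cdot u_1<0$, so $w=u_2$. This is impossible, as the $l$th coordinate of $u_2$ is zero.

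Therefore $u_1+\cdots+u_s=\be_{i_s}-\be_j$ for all $s$. By Lemma~\ref{lem:roots}(1) and \eqref{eq:mu}, a positive root $x$ containing $u$ has nonnegative product with each of these sums. That is,
\begin{equation}\label{eq:xj}
x_j\leq x_{i_s}\ \text{ for all } s\geq1,\quad\text{and in particular } x_j\leq1 .
\end{equation}
Fix distinct $l,l'\in J$. Neither lies in $E$, so \eqref{eq:zl} and \eqref{eq:xj} show that $z^l$ and $z^{l'}$ are equal to $1$ on all of $E$. They are thus orthogonal to $A$, and so both have coefficient $s$ at $u_s$ for $1\leq s\leq c$.

We claim that the root $p=z^l\wedge z^{l'}$ is heavy. Both $p$ and $z^l\vee z^{l'}$ contain $u$, and their $j$th coordinates add up to $2$. So $p_j=1$ by \eqref{eq:xj}. It follows that $z^j\cdot p\geq2-1>0$, so $z^j$ and $p$ contain a common vertex. The $j$th coordinates of the roots $z^j\wedge p$ and $z^j\vee p$ add up to $3$, and the second is at most $1$ by \eqref{eq:xj}. So $z^j\wedge p$ is heavy, and then $p$ is heavy by Lemma~\ref{lem:roots}(3).

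Let $g$ be the peak of $p$. At most one vertex of $G_+$ has head $g$, while $z^l-p$ and $z^{l'}-p$ contain no common vertex. After exchanging $l$ and $l'$ if necessary, we get $(z^l-p)_g\geq0$, and so $g=l$. Then $y=z^{l'}-p$ has $y_l=-2$. Hence there is a unique vertex $w\in G_+$ with head $l$, and $m_w(y)\geq2$. The element $y$ contains none of $u_1,\ldots,u_c$, so $w\cdot v=0$. If $w$ were neutral, this would give $w=\be_{l''}-\be_l$ with $l''\in J$, contrary to \eqref{eq:nodiff}. So $a_w\geq3$.

Let $y'$ be the sum of the vertices contained in $y$, and let $y''=y-y'$. None of these vertices is the center, so each has nonnegative product with $y'$, and $w\cdot y'>0$. Since $y''$ contains $w$, we have $y'\cdot y''>0$. Therefore
\[
\chi(p+y')+\chi(p+y'')=\chi(p)+\chi(z^{l'})-y'\cdot y''<2 ,
\]
which contradicts $\chi\geq1$ on $\Lambda\setminus\{0\}$.
\end{proof}

\section{Counting contact structures and spherical $3$-manifolds}\label{sec:count}

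\begin{proof}[Proof of Theorem~\ref{thm:small}]
By Theorem~\ref{thm:main}, a presentation that bounds has a balanced pair. So we may assume $r_1=b/a=1-r_3$, and then $e_0\geq-1$. Write $e(Y)=e_0+1+r_2=Q/P$ in lowest terms, and let $P/Q=[n,b_1,\ldots,b_\nu]$ with $n\geq1$ and $b_j\geq2$. Regard $M_{e_0}$ as the result of $e_0+1$ Legendrian surgeries on fibers of $M_{-1}$, and put these knots at the start of the second leg. The second leg then becomes a contact $(-P/Q)$-surgery, whose first knot is stabilized $n-1$ times.

Suppose the first and third legs are balanced. Cancelling them leaves this surgery on a fiber of the tight $S^1\times S^2$. Its first knot cancels the $1$-handle, and what remains is the usual Legendrian surgery diagram for the lens space with continued fraction $[b_1,\ldots,b_\nu]=Q/(nQ-P)$. If $\nu=0$ this is $S^3$. Otherwise, by \cite{H1}, it is a Wahl lens space exactly when $Q=m^2$, $nQ-P=mh-1$ for some coprime $0<h<m$, and all stabilizations of level at least two have one sign. This proves the first assertion.

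Now assume \eqref{eq:euler}. The presentations just found are indexed by
\begin{itemize}
\item $\varepsilon\in\{0,1\}$, which is $0$ if the first leg is positive and $1$ if the third is;
\item the number $x\in\{0,\ldots,n-1\}$ of positive stabilizations of level one in the second leg;
\item when $m>1$, a number $\eta\in\{0,1\}$, which is $1$ if the other stabilizations of the second leg are positive.
\end{itemize}
For $m=1$ put $\eta=0$. The manifold $Y$ is an $L$-space with $e_0\geq-1$, and each tight structure on it is isotopic to one given by a fiber presentation \cite{GLS, LS}. Matkovi\v c \cite{M1} proved that two tight structures on a small Seifert fibered $L$-space are isotopic if and only if they induce the same spin$^c$ structure. So we count spin$^c$ structures.

In one leg, let $\mu_j$ be the meridian of $K_j$, let $g_j=\mu_j+\cdots+\mu_\ell$, and let $c_j$ be the number of stabilizations of level $j$. Changing one of them from negative to positive raises the rotation numbers of $K_j,\ldots,K_\ell$ by two. It therefore changes the spin$^c$ structure by the Poincar\'e dual of $g_j$ \cite{Gompf98, DGS}. We label a presentation by the sum in $H_1(Y)$ of these classes over its positive stabilizations.

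Let $f$ be the class of a regular fiber. Surgery on $K_j$ imposes the relation
\[
f=g_j-g_{j+1}+c_1g_1+\cdots+c_jg_j,\qquad\text{where } g_{\ell+1}=0 .
\]
For a leg with coefficient $-p/q$ and $o=g_\ell$, these relations give $f=po$, $g_1=qo$ and $\sum c_jg_j=f-o$. The remaining relation says that the three classes $g_1$ add up to $f$. So $H_1(Y)$ is generated by $o_1,o_2,o_3$, subject to
\[
f=ao_1=Po_2=ao_3=bo_1+Qo_2+(a-b)o_3 .
\]
With $z=o_1-o_3$, these become $az=0$, $Qo_2=-bz$ and $ao_3=Po_2$. The group has order $a^2Q$. Its quotient by $z$ has order $aQ$, and its quotient by $z$ and $o_2$ has order $a$. So $z$ has order $a$, and $o_2$ has order $Q=m^2$ modulo $z$. Since $P-1-(n-1)Q=m(m-h)$, the presentation $(\varepsilon,x,\eta)$ has label
\begin{equation}\label{eq:label}
f-o_3+(\varepsilon-1-bx)z+\eta\,m(m-h)\,o_2 .
\end{equation}
Reducing modulo $z$ recovers $\eta$. For fixed $\eta$, the number of labels is the number of residues $x-\varepsilon b^*$ modulo $a$. These residues fill two arcs of length $n$ in $\Z/a$, starting at $0$ and at $-b^*$, so there are $N$ of them. If $r_2\notin\{r_1,r_3\}$, no other pair of legs is complementary, and we obtain the first row of the table.

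Otherwise we may assume $r_2=r_1$. The presentations in which the second and third legs are balanced form a second family. Its labels are obtained from \eqref{eq:label} by exchanging $o_1$ and $o_2$, which replaces $z$ by $z'=o_2-o_3$. The quotient of $H_1(Y)$ by $z$ and $z'$ is cyclic of order $Q$, so $z$ and $z'$ generate a copy of $(\Z/a)^2$. Passing to this quotient shows that a label common to the two families has the same $\eta$ in both. For $\eta=0$, the only common label is $f-o_3$, which occurs for $\varepsilon=1$ and $x=0$. If $m>1$, reversing all signs conjugates the spin$^c$ structure, preserves each family, and exchanges the two values of $\eta$. So there is also exactly one common label for $\eta=1$. Each value of $\eta$ thus contributes $2N-1$ structures.

Finally, the first two legs are complementary here only if all $r_i=\frac12$. Then $P=2$, which forces $m=1$, since $P\geq m+1\geq3$ when $m>1$. If the first two legs have opposite signs, then one of them is opposite to the third, so the presentation has already been counted.
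\end{proof}

\begin{example}\label{ex}
The dihedral manifold $Y(-1;\frac12,\frac47,\frac12)$ has $a=m=n=2$ and $b=h=1$. Here $H_1(Y)=\Z/16$, the class $o_2$ has order $8$, and $z=4o_2$. Up to a constant, the eight presentations that bound have labels $(4\varepsilon+4x+2\eta)o_2$. They give exactly four contact structures.
\end{example}

\begin{proof}[Proof of Corollary~\ref{cor:spherical}]
A lens space has at most two universally tight structures. Any other spherical manifold $Y$ is a small Seifert fibered space with multiplicities $(2,2,p)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. If $e(Y)<0$, it bounds no symplectic rational homology ball \cite{EOT1}. If $e(Y)>0$ and it does bound one, we apply Theorem~\ref{thm:small}, in which $a=2$ or $a=3$.

If $a=2$ and $r_2\neq\frac12$, then $N=2$ and the count is two or four. In the remaining cases $r_2=\frac12$, so $P=2$, $m=1$ and $n=2$. The count is then $2N-1=3$ for $a=2$, and $N=3$ for $a=3$. Example~\ref{ex} attains the bound.
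\end{proof}

\end{document}
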